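\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title{Conjugacy From the Dimension Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a shift equivalence class of mixing shifts of finite type contains only finitely many conjugacy classes. Their number is at most the product of the positive integers which do not occur as least periods. In particular Williams' conjecture, which is false in general, is true whenever no period is missing. This solves the little shift equivalence problem: a mixing shift of finite type with the zeta function of a full shift is conjugate to that full shift. The same product bounds the index of the image of the dimension representation. The proof deforms one presentation into another over a ring of convergent integer power series, and cancels an obstruction in $K_2$ by rotating periodic orbits.
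\end{abstract}

\maketitle

\section{Introduction}

A Smale space is a compact metric space with a homeomorphism that has local contracting and expanding coordinates. The totally disconnected ones are the shifts of finite type (SFTs). Each SFT is conjugate to the shift $X_A$ on the bi-infinite paths of a finite directed graph with adjacency matrix $A$. Throughout, mixing SFTs are assumed to be infinite.

Killough and Putnam \cite{KP} recover the Bowen measure of a Smale space by counting the heteroclinic points in which the iterates of a piece of unstable set meet a piece of stable set. In $X_A$ these counts have the form $uA^kw$, for a row vector $u$ and a column vector $w$, and the measure comes from their leading asymptotic term. The full counts define a pairing between Krieger's two dimension groups \cite{Kr}, the invariants from which Putnam's homology for Smale spaces \cite{Pu} is built. The basic question about these invariants is how much of the system they determine.

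Williams \cite{Wi} conjectured that they determine it completely. In his terms, shift equivalent matrices should define conjugate SFTs. Kim and Roush \cite{KR99} disproved this for mixing SFTs, using the sign-gyration condition of \cite{KRW92}, and Wagoner \cite{Wa} gave a second approach through $K_2(\Z[t]/(t^2))$. Those counterexamples have no points of period one or two. Little has been known in the positive direction. To our knowledge, it has remained open whether a shift equivalence class contains finitely many conjugacy classes, and whether the conjecture holds even for the class of the full $2$-shift; see \cite{Bo} and \cite[Chapter 7]{LM}.

Our goal is to show that missing periods are the only source of failure. The main result is Theorem \ref{main}, which is proved in section 5. In section 3 we use the series $u(I-tA)^{-1}w$ of heteroclinic counts to give shift equivalent systems a vertex in common. Section 4 contains the $K$-theory that we need.

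Several of our tools come from earlier work. Conjugacies given by elementary operations on polynomial matrices are due to Kim, Roush and Wagoner \cite{KRW00} and Boyle and Wagoner \cite{BW}. Splitting periodic orbits off a power series appears in \cite{KOR} and \cite{BBG}. Our common vertex plays the part of a magic word for an almost one-to-one resolving map, as in the work of Ashley \cite{As}. The plan of combining openness with connectedness resembles the path method of Kim and Roush for matrices over dense subrings of $\mathbb{R}$; see \cite{BKR}. Rounding a real power series by multiplying it with a unit goes back to Harbater \cite{Ha}.

\section{Main Results}

Let $A$ be a primitive matrix. We write its dimension group as the $\Z[t]$-module $G(X_A)$ with a column $e=(e_i)$ of generators and the relations $e=tAe$, ordered by the cone that the elements $t^ke_i$ generate. The element $t$ acts invertibly. A conjugacy induces an isomorphism of these ordered modules, and the powers of the shift induce the powers of $t$.

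Two mixing SFTs $X_A$, $X_B$ are \emph{shift equivalent} precisely when their ordered modules are isomorphic. Moreover, up to a power of $t$, every isomorphism has the form $e\mapsto Se'$, where $e'$ is the column of generators for $B$ and $S$ is a strictly positive integer matrix with $AS=SB$. See \cite{Kr} and \cite[\S 7.5]{LM}.

\begin{definition}
Let $X$ be a mixing SFT. A positive integer $k$ is a \emph{missing period} if $X$ has no point of least period $k$. We write $d(X)$ for the product of the missing periods, the empty product being $1$.
\end{definition}

There are finitely many missing periods, and they depend only on the shift equivalence class.

\begin{thrm}\label{main}
Let $X_1,\dots,X_m$ be mixing SFTs, and let $\theta_\nu:G(X_\nu)\to G$ be isomorphisms of ordered $\Z[t]$-modules. If $m>d(X_1)$, then for some $\mu\ne\nu$ there is a conjugacy $X_\nu\to X_\mu$ which induces $\theta_\mu^{-1}\theta_\nu$.
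\end{thrm}

We may take the $X_\nu$ to be pairwise non-conjugate, or we may take them all equal. These two choices give the following.

\begin{thrm}\label{finite}
Let $X$ be a mixing SFT.
\begin{enumerate}
\item The mixing SFTs shift equivalent to $X$ form at most $d(X)$ conjugacy classes.
\item The automorphisms of the ordered module $G(X)$ which are induced by automorphisms of $X$ form a subgroup of index at most $d(X)$.
\end{enumerate}
In particular, if $X$ has points of every least period $k\ge2$, then every mixing SFT shift equivalent to $X$ is conjugate to $X$, and the dimension representation of $X$ is surjective.
\end{thrm}

\begin{cor}
A mixing SFT with zeta function $(1-nt)^{-1}$ is conjugate to the full $n$-shift. Two strictly positive integer matrices define conjugate SFTs if and only if they are shift equivalent.
\end{cor}

\begin{proof}
In the first case the dimension group has rank one and is isomorphic to $\Z[1/n]$, with $t$ acting as $1/n$. Every strictly positive matrix other than $[1]$ defines an SFT containing the full $2$-shift, which has no missing period.
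\end{proof}

\begin{cor}
Conjugacy is decidable for mixing SFTs having points of every least period $k\ge 2$. For each fixed mixing SFT $X$, there is an algorithm which decides whether a given mixing SFT is conjugate to $X$.
\end{cor}

\begin{proof}
Shift equivalence is decidable \cite{KR88}, which gives the first statement. For the second, fix a finite list of representatives of the conjugacy classes in the shift equivalence class of $X$. Given an SFT in that class, search through block codes until a conjugacy to a member of the list is found.
\end{proof}

\begin{remark}
\begin{itemize}
\item By \cite{KR99}, the number $d(X)$ cannot be replaced by $1$ in general.
\item When periods are missing we do not determine the exact number of conjugacy classes, and we do not obtain an algorithm that is uniform in $X$.
\end{itemize}
\end{remark}

\section{Polynomial Presentations and a Common Vertex}

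We put $R=\Z[t]$. Inequalities between polynomials, series and matrices are meant coefficientwise.

A \emph{presentation} is a square matrix $P\ge0$ over $R$ with $P(0)$ nilpotent. Its graph has one edge of length $a$ from $i$ to $j$ for each monomial $t^a$ in $P_{ij}$, counted with multiplicity. There are no cycles of length zero. The bi-infinite paths, run against integer time so that an edge of length $a$ takes $a$ units, form an SFT. The presentation $tA$ gives $X_A$. We call $P$ \emph{mixing} if its graph is strongly connected, is not a single cycle, and has cycle lengths with greatest common divisor $1$.

We describe $P$ by its \emph{rows}, the linear forms $\rho_i=e_i-\sum_jP_{ij}e_j$. The dimension group has generators $e_i$ and relations $\rho_i=0$. We use the following standard moves; see \cite{BW} and \cite[\S 2.4]{LM}.
\begin{enumerate}
\item \emph{Expansion} of an edge $i\to j$ of length $a$, with $i\ne j$. The edge is replaced by its concatenations with the edges leaving $j$. This changes $\rho_i$ to $\rho_i+t^a\rho_j$.
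\item \emph{Backward expansion} of such an edge. It is replaced by its concatenations with the edges entering $i$. This substitutes $e_i+t^ae_j$ for $e_i$ in every row.
\item Out-splitting or in-splitting a vertex, subdividing an edge, or routing some of the edges that leave a vertex through one new vertex.
\item Adjoining a vertex with no incoming edges.
\end{enumerate}
Each move is a local recoding of paths. It gives a conjugacy, preserves $\det(I-P)$, and induces the evident isomorphism of dimension groups.

\begin{lem}\label{onerow}
Suppose that two presentations differ only in row $i$, and that $\rho_i'=\rho_i+\sum_{j\ne i}x_j\rho_j$ with $x_j\in R$. Then expansions take them to the same presentation.
\end{lem}

\begin{proof}
Let $K\ge\max_j\deg x_j$. In the first presentation, keep expanding the edges $i\to j$, $j\ne i$, of length at most $K$. This terminates, since there are no cycles of length zero. The result is a row $\rho_i+\sum_{j\ne i}y_j\rho_j$, with $\deg y_j\le K$, whose coefficients outside column $i$ are divisible by $t^{K+1}$. These properties determine the $y_j$, because $I-P$ with row and column $i$ removed is invertible modulo $t^{K+1}$. If the second presentation gives $y'_j$, then $x_j+y_j'$ has the same properties. So the two resulting rows agree.
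\end{proof}

\begin{lem}\label{room}
Suppose that deleting the vertex $d$ from a presentation leaves a mixing graph, and that $d$ has an edge into that graph. Let $u\ge0$ be a row vector over $R$ with $u_d=0$. For every large $L$, expansions of edges leaving $d$ achieve $P_{dj}\ge t^Lu_j$ for all $j$. The transposed statement holds for backward expansions.
\end{lem}

\begin{proof}
For each monomial of $u$, choose a path which leaves $d$ and does not return, so that none of these paths is an initial segment of another. By mixing, for large $L$ each can be prolonged to have the required length and terminal vertex. Now expand along these paths.
\end{proof}

Let $P$ be a presentation with a distinguished vertex $0$. We write $N$ for the matrix obtained by deleting that vertex, and $Q(P)$ for the $R$-module with all the generators $e_i$ but only the relations $\rho_i=0$, $i\ne0$. Let $z\in Q(P)$ be the class of $\rho_0$. The dimension group is then $Q(P)/Rz$.

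\begin{prop}\label{pointed}
In the setting of Theorem \ref{main}, the $X_\nu$ have mixing presentations $P_\nu$, each with a distinguished vertex $0$, such that
\begin{enumerate}
\item $N_\nu$ is mixing, and its SFT has the same least periods as $X_\nu$;
\item every vertex of $N_\nu$ has an edge to $0$;
\item the modules $Q(P_\nu)$ can be identified with one module $Q$, preserving $e_0$ and $z$, so that the resulting identifications of dimension groups are the maps $\theta_\mu^{-1}\theta_\nu$, up to powers of $t$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that a mixing SFT $X$ has an adjacency matrix $A$ from which one edge can be deleted, leaving a primitive matrix $C$ with the same least periods.

Take a proper mixing SFT inside $X$, and add finitely many periodic orbits to get a proper subshift $Z$ with the same least periods as $X$. In a graph for $X$, choose a cycle $v$ which is not a word of $Z$, and forbid a high power of $v$. Any two words of $Z$ can still be joined, since they can be joined in $X$ by a path of bounded length. So $Z$ lies in a proper mixing SFT. In a higher block graph, this SFT is carried by a maximal proper strongly connected subgraph. By maximality, the remaining edges form one path with both ends in the subgraph. Treat this path as a single edge, put a vertex on it, and use Lemma \ref{room} to produce two parallel edges of equal length. Now subdivide all edges into unit steps, letting these two share every step but the last. Either of the two last steps can be deleted.

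Choose such matrices $A_\nu$, $C_\nu$ for $X_\nu$. Let $S_\nu$ be strictly positive matrices with $A_\nu S_\nu=S_\nu A_{\nu+1}$ which induce $\theta_{\nu+1}^{-1}\theta_\nu$ up to powers of $t$. Choose strictly positive integer row vectors $u_\nu$ and column vectors $w_\nu$ with
\[
u_{\nu+1}=u_\nu S_\nu,\qquad w_\nu=S_\nu w_{\nu+1}.
\]
Thus the heteroclinic counts $u_\nu A_\nu^kw_\nu$ do not depend on $\nu$. For positive integers $L,L'$, define a module $Q_\nu$ and an element $e_0$ of it by
\begin{equation}\label{Qnu}
Q_\nu=\langle\, e,z \mid (I-tA_\nu)e=t^{L'}w_\nu z\,\rangle,\qquad e_0=z+t^Lu_\nu e .
\end{equation}
The assignment $e\mapsto S_\nu e$, $z\mapsto z$ defines a map $Q_\nu\to Q_{\nu+1}$ preserving $e_0$. It is an isomorphism on the free submodules $Rz$ and on the quotients by them, so it is an isomorphism. It remains to realize \eqref{Qnu} by a presentation, for all large $L$ and then all large $L'$. We drop the subscript $\nu$.

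Start with the presentation $tA$ and the relations $\rho_i=t^{L'}w_iz$. Put a vertex $d$ on the edge outside $C$, with $w_d=0$. By Lemma \ref{room}, expand the edges leaving $d$ until they include $2t^Lu$. The module is unchanged if we perform the same row operations on $w$, and this makes $w_d$ a nonzero polynomial, with $w_d\ge0$. Out-split $d$ into $d_1$ and $d_2$, where $d_1$ takes exactly the edges $t^Lu$. Put $w_{d_1}=0$ and $w_{d_2}=w_d$. The module is again unchanged, and in it $e_{d_1}=t^Lue$.

The graph without $d_1$ is mixing. By Lemma \ref{room}, expand the edges entering $d_1$ backward until they include $2t^{L'}w$. This is a change of generators which fixes $e_{d_1}$ and $z$. Next in-split $d_1$, creating a vertex $0$ which takes the incoming edges $t^{L'}w$. For $i\ne0$ the row $\rho_i$ becomes
\[
\rho_i-t^{L'}w_i(e_0-e_{d_1}),
\]
and $\rho_0=\rho_{d_1}+e_0-e_{d_1}$. So the new presentation realizes \eqref{Qnu}, with $z=e_0-e_{d_1}$.

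The graph without $0$ is strongly connected and contains $C$, which gives (1). All its vertices except $d_1$ have an edge to $0$. Expanding one edge from $d_1$ into $C$ gives (2), and preserves (1) and (3).
\end{proof}

\section{Convergent Power Series and $K_2$}

Fix $0<r<1$, and let $\cA$ be the Banach ring of series $a=\sum_{k\ge0}a_kt^k$ with integer coefficients and $\|a\|=\sum|a_k|r^k<\infty$. Matrices are normed by the same formula, using an operator norm on the coefficients. The subring $R$ is dense. An element of small norm is divisible by a high power of $t$.

We recall some facts from \cite[Chapter III]{We}. For a commutative ring $B$ and $n\ge3$, the Steinberg group $\St_n(B)$ has generators $x_{ij}(a)$, for $a\in B$ and $i\ne j$, and relations
\begin{gather*}
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\ne k),\\
[x_{ij}(a),x_{kl}(b)]=1\quad(j\ne k,\ i\ne l).
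\end{gather*}
The \emph{matrix} of a word in these letters is the corresponding product of elementary matrices, and words act on matrices by left multiplication. The \emph{stages} of a word are the matrices of its terminal segments. A \emph{loop} is a word with matrix $I$. In $\St(B)=\varinjlim\St_n(B)$ the loops form the central subgroup $K_2(B)$. The group $K_2(\Z)$ is generated by one element, written $\{-1,-1\}$.

For $p,q\in\cA$ with $v=1-pq$ a unit, the word
\[
T_{ij}(p,q)=x_{ij}(p/v)\,x_{ji}(q)\,x_{ij}(-p)\,x_{ji}(-q/v)
\]
has matrix $\diag(v^{-1},v)$ in the places $i,j$. Its inverse is the product of the Dennis--Stein symbol $\langle-p,-q\rangle\in K_2(\cA)$ and a word $h_{ij}(v)$ which depends only on $v$. The symbols satisfy $\langle a,1\rangle=1$ and
\begin{equation}\label{DS}
\langle a,b\rangle=\langle b,a\rangle^{-1},\quad
\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\quad
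\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle .
\end{equation}
Put $\sigma_k=\langle t^{k-1},t\rangle$. The last relation gives $\langle t^i,t^j\rangle=\sigma_{i+j}^j$ and $\langle-t^{k-1},-t\rangle=\sigma_k\langle-t^k,-1\rangle$. Hence
\begin{equation}\label{sigma}
\sigma_k^k=1,\qquad \sigma_k=T_{ij}(t^{k-1},t)^{-1}\,T_{ij}(t^k,1).
\end{equation}

\begin{lem}\label{small}
Fix $n\ge3$. There is a constant $C$ such that the following hold for all small $\delta>0$.
\begin{enumerate}
\item Each $Z\in\SL_n(\cA)$ with $\|Z-I\|\le\delta$ is the matrix of a word with at most $C$ letters, whose entries have norm at most $C\sqrt\delta$.
\item If $\|a\|\le\delta$, then $x_{kl}(c)x_{ij}(a)x_{kl}(-c)$ is equal in $\St_n(\cA)$ to a word with at most $C$ letters, whose entries have norm at most $C(1+\|c\|)\sqrt\delta$. The entries lie in $R$ if $a$ and $c$ do.
\end{enumerate}
\end{lem}

\begin{proof}
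Let $h$ be least with $r^h\le\sqrt\delta$. If $\|a\|\le\delta$ then $t^h$ divides $a$, so $a=pq$ with $p=t^h$ and $\|p\|,\|q\|\le\sqrt\delta/r$.

For (1), Gaussian elimination reduces $Z$ to a diagonal matrix near $I$. This is a product of $n-1$ matrices $\diag(v^{-1},v)$ with $v$ near $1$. Factor $1-v=pq$ as above and use $T_{ij}(p,q)$.

Statement (2) follows directly from the relations unless $(k,l)=(j,i)$. In that case, first write $x_{ij}(a)=[x_{is}(p),x_{sj}(q)]$ with a third index $s$.
\end{proof}

\begin{lem}\label{approx}
Suppose that a word $\omega$ over $\cA$ is equal in $\St_n(\cA)$ to a word $U$ over $R$. For each $\epsilon>0$ there is a word over $R$, with exactly the same matrix, each of whose stages is within $\epsilon$ of a stage of $\omega$.
\end{lem}

\begin{proof}
In the free group on the letters, $U\omega^{-1}$ is a finite product of conjugates of Steinberg relators and their inverses. Truncate every entry in this identity at degree $K$, and take matrices. For large $K$ the word $U$ is unchanged, and $\omega$ becomes a polynomial word $\omega_K$ whose stages converge to those of $\omega$.

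Each relator becomes either $I$ or an elementary matrix whose entry is a polynomial tending to $0$ with $K$. The conjugating words have fixed lengths and bounded polynomial entries. By repeated use of Lemma \ref{small}(2), $U$ has the same matrix as $\eta_K\omega_K$, where $\eta_K$ is a polynomial word of bounded length whose entries tend to $0$. Take $K$ large.
\end{proof}

The next result shows that, apart from explicit symbols, every loop can be kept close to the identity.

\begin{prop}\label{K2}
Let $n\ge5$ and $\epsilon>0$. Let $\cS\subset K_2(\cA)$ be generated by the loops on $n$ indices whose stages all lie within $\epsilon$ of $I$. Then the class of any loop on $n$ indices lies in the subgroup generated by $\cS$, $\{-1,-1\}$ and the $\sigma_k$, $k\ge2$.
\end{prop}

\begin{proof}
Let $\cA_{\mathbb R}$ be defined as $\cA$ was, but with real coefficients. Put
\[
G_M=\{g\in\SL_n(\cA_{\mathbb R}) \mid g\equiv I \bmod t^M\},\qquad \Gamma_M=G_M\cap\SL_n(\cA),
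\]
and let $O_\delta=\{g\in G_M \mid \|g-I\|<\delta\}$. The homotopy $g(t)\mapsto g(st)$, $0\le s\le1$, shows that $G_M$ and $O_\delta$ are contractible.

\emph{Step 1. For each $\delta>0$, we have $G_M=\Gamma_MO_\delta$ once $M$ is large.}
Let $g\in G_M$ have integer coefficients in the degrees below $k$, where $k\ge M$. Since $\det g=1$, its coefficient in degree $k$ has integer trace. That coefficient is therefore the sum of an integer matrix and a traceless real matrix $Y_k$ whose norm is bounded in terms of $n$ alone. Then $g\exp(-t^kY_k)$ has integer coefficients through degree $k$. Repeat this for $k=M,M+1,\dots$. The ordered product $\phi=\prod_k\exp(-t^kY_k)$ converges in $G_M$, and $g\phi\in\Gamma_M$. Moreover $\|\phi^{-1}-I\|=O(r^M)$, uniformly in $g$.

\emph{Step 2. For large $M$ there is a homomorphism $\psi:\Gamma_M\to\St(\cA)/\cS$ such that $\psi(g)$ has matrix $g$.}
We use Macbeath's theorem \cite[Theorem I.8.10]{BH}. Suppose that a group $\Gamma$ acts by homeomorphisms on a simply connected space, and that the translates of a path connected open set $O$ cover the space. Then $\Gamma$ is generated by $\Sigma=\{s \mid sO\cap O\ne\emptyset\}$, and all relations follow from those of the form $s_1s_2=s_3$ with $s_i\in\Sigma$.

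Take $\delta$ small, take $M$ so large that $r^M<\delta$ and $G_M=\Gamma_MO_{\delta/20}$, and let $O=O_\delta$. The elements of $\Sigma$ are within $3\delta$ of $I$. For $s\in\Sigma$, let $\psi(s)$ be the class of a word given by Lemma \ref{small}(1). A loop of bounded length with sufficiently small entries belongs to $\cS$. So, if $\delta$ is small enough, $\psi$ respects the relations.

\emph{Step 3. The group $\psi(\Gamma_M)$ contains the image of the normal subgroup of $\St_n(\cA)$ generated by the $x_{ij}(a)$, $a\in t^M\cA$.}
If $a\in t^M\cA$ and $\|a\|<\delta$, then $x_{ij}(a)$ differs by a short loop with small entries from the word chosen for its matrix. So it lies in $\psi(\Gamma_M)$. Such elements $a$ generate $t^M\cA$ additively.

The group $\St_n(\cA)$ is generated by the letters $x=x_{kl}(c)$ with $\|c\|\le1$. By Macbeath's theorem applied to $O_{\delta/20}$, the group $\Gamma_M$ is generated by elements $s$ within $3\delta/20$ of $I$. For these, the matrix $xsx^{-1}$ lies in $\Gamma_M\cap O_\delta\subset\Sigma$. By Lemma \ref{small}(2), $x\psi(s)x^{-1}$ is given by a word of bounded length whose entries tend to $0$ with $\delta$. If $\delta$ was chosen small enough, it follows that $x\psi(s)x^{-1}=\psi(xsx^{-1})$. So $\St_n(\cA)$ normalizes $\psi(\Gamma_M)$.

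\emph{Step 4. Reduction modulo $t^M$.}
Let $B=\cA/t^M\cA=\Z[t]/(t^M)$. As $tB$ is a radical ideal, the kernel of $K_2(B)\to K_2(\Z)$ is generated by the symbols $\langle a,b\rangle$ with $a$ or $b$ in $tB$ \cite[Theorem III.5.11.1]{We}. For $k\ge1$, let $F_k$ be generated by those with $a\in t^iB$, $b\in t^jB$ and $i+j=k$. Then $F_{2M}$ is trivial. By the first two relations in \eqref{DS}, such a symbol, taken modulo $F_{k+1}$, is a bi-additive function of the coefficients of $t^i$ in $a$ and $t^j$ in $b$. So $F_k/F_{k+1}$ is generated by the elements $\langle t^i,t^j\rangle=\sigma_k^j$. Thus $K_2(B)$ is generated by $\{-1,-1\}$ and the $\sigma_k$, and $\sigma_1=1$.

Now take a loop on $n$ indices. After multiplying it by such generators, we may assume that it is trivial in $K_2(B)$. For a commutative Noetherian ring of Krull dimension $D$, the map $\St_n\to\St$ is injective when $n\ge D+3$ \cite{vdK}. Since $B$ has dimension $1$, our loop is trivial in $\St_n(B)$. It therefore lies in the normal subgroup of Step 3, and its class modulo $\cS$ is $\psi(g)$ for some $g$. Comparing matrices gives $g=I$.
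\end{proof}

\section{Proof of Main Result}

We first describe the deformations over $\cA$ which give conjugacies. We then construct enough of them to prove the theorem.

Fix presentations $P_\nu$ as in Prop. \ref{pointed}. Let $J_\nu$ be the vertex set of $N_\nu$, and let $c_\nu$ be the column of edges from $J_\nu$ to $0$. There is a unique $R$-linear map $\gamma:Q\to\Z[[t]]$ with $\gamma(e_0)=1$. Its values on the generators indexed by $J_\nu$ are the entries of $(I-N_\nu)^{-1}c_\nu$. Hence $\gamma(z)=1-F$, where $F$ counts the first return loops at $0$ by length. In particular $F$ does not depend on $\nu$. Neither does
\[
\det(I-N_\nu)=\det(I-P_\nu)/(1-F),
\]
because shift equivalent systems have the same zeta function.

The SFT of $N_\nu$ has positive entropy, smaller than that of $X_\nu$. So we can fix $r<1$ strictly between the least positive zeros of $\det(I-P_\nu)$ and $\det(I-N_\nu)$. We use this $r$ to define $\cA$. Then $N_\nu(r)$ has spectral radius less than $1$, the map $\gamma$ takes values in $\cA$, and $F(r)>1$.

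Choose a polynomial $f$ and a monomial $f_0=t^a$ such that $f\ge0$, $f+f_0\le F$, $f(r)>1$, and the exponents in $f$ have greatest common divisor $1$. Let $\beta\in(0,r)$ satisfy $f(\beta)=1$, and put
\[
\cK=\{c\in\cA \mid c(\beta)>0,\ c/(1-f)\ge0\}.
\]
This set contains the nonzero nonnegative elements of $\cA$, and is closed under multiplication by them and under addition.

\begin{lem}\label{open}
Fix finitely many monomials $b_j=t^{k_j}$. The conditions
\[
c\in\cK,\qquad h_j+cb_j/(1-f)\ge0
\]
on elements $c,h_j\in\cA$ are open. If they hold and $c,h_j\in R$, then every sufficiently long truncation $y$ of $c/(1-f)$ satisfies
\[
y\ge0,\qquad c-y(1-f)\ge0,\qquad h_j+yb_j\ge0 .
\]
\end{lem}

\begin{proof}
By the renewal theorem, the $k$th coefficient of $1/(1-f)$ is asymptotic to a positive multiple of $\beta^{-k}$. Since $\beta<r$ and $c(\beta)>0$, the same is true of each series in the conditions. A perturbation of norm $\delta$ changes the $k$th coefficient by $O(\delta\beta^{-k})$. For small $\delta$ it does not change any fixed number of initial coefficients. This proves openness.

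Truncate at a degree $K$ exceeding the degrees of $c$ and the $h_j$. Through degree $K$, the polynomial $c-y(1-f)$ vanishes, and $h_j+yb_j$ agrees with a nonnegative series. In higher degrees these two polynomials agree with $yf$ and $yb_j$.
\end{proof}

Let $J$ be the disjoint union of the $J_\nu$. Each $i\in J$ gives a class in $Q$, and we write $\gamma_i\in\cK$ for its image under $\gamma$. Put $b_i=t^\kappa$, where $\kappa>\deg(f+f_0)$. We take $\kappa$ so large that Lemma \ref{room} applies in each $P_\nu$ at the vertex $0$, with $L=\kappa$ and $u_j=1$ for $j\in J_\nu$, and so that
\begin{equation}\label{budget}
f_0-\sum_{i\in J}b_i\gamma_i\in\cK .
\end{equation}

We will enlarge $J$ finitely many times by \emph{auxiliary indices}. For an auxiliary index $i$, we choose any polynomial $\gamma_i\in\cK$, give $i$ the class $\gamma_ie_0\in Q$, and let $b_i$ be a positive power of $t$ high enough to preserve \eqref{budget}. Matrices already defined are extended by an identity block. We regard $\gamma=(\gamma_i)$ as a column and $b=(b_i)$ as a row.

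\begin{definition}
A $J\times J$ matrix $V$ over $\cA$ is \emph{admissible} if
\begin{enumerate}
\item the entries of $V\gamma$ lie in $\cK$;
\item $I-V+V\gamma b/(1-f)\ge0$;
\item $I-V(0)$ is nilpotent.
\end{enumerate}
A word $\omega$ is a \emph{path} from $V$ to $\omega V$ if $ZV$ is admissible for every stage $Z$ of $\omega$.
\end{definition}

By Lemma \ref{open}, admissibility is an open condition. It survives the enlargement of $J$. If $I-V\ge0$, then (2) follows from (1). In particular, by Prop. \ref{pointed}(2), the matrix $V_\nu$ which is $I-N_\nu$ on $J_\nu$ and the identity elsewhere is admissible.

Let $\Lambda$ be the module of $R$-linear relations in $Q$ between $e_0$ and the classes indexed by $J$. A relation whose coefficients on $J$ form the row vector $v$ has coefficient $-v\gamma$ on $e_0$. So we may record a basis of $\Lambda$ as a $J\times J$ matrix.

For each $\nu$ we get a basis $W_\nu$ as follows. For $i\in J_\nu$ take row $i$ of $P_\nu$. For $i\notin J_\nu$ take a relation expressing $e_i$ in terms of $e_0$ and the generators indexed by $J_\nu$; for auxiliary $i$ we take $e_i-\gamma_ie_0$. Over $\cA$ we have
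\[
W_\nu=L_\nu V_\nu,
\]
where $L_\nu$ is a product of commuting letters $x_{ij}(a)$ with $i\notin J_\nu$ and $j\in J_\nu$.

The bases $W_\nu$ have the same determinant, and $K_1(R)=\{\pm1\}$ \cite[Chapter III]{We}. So, after adjoining auxiliary indices, any two of them are related by a word over $R$.

\begin{prop}\label{realize}
Let $U$ be a word over $R$ with $UW_\nu=W_\mu$. Suppose that $L_\mu^{-1}UL_\nu$ is equal in $\St(\cA)$ to a path $\omega$ from $V_\nu$ to $V_\mu$. Then there is a conjugacy $X_\nu\to X_\mu$ inducing the identity on $Q/Rz$.
\end{prop}

\begin{proof}
Enlarge $J$ so that the equality holds in $\St_n(\cA)$, where $n=\#J$. We may add $R$-combinations of the rows of $W_\nu$ indexed by $J_\nu$ to its other rows. This changes the entries of $L_\nu$ by arbitrary polynomials. With the corresponding change in $U$, it leaves $L_\mu^{-1}UL_\nu$ fixed. So we may assume that the entries of $L_\nu$, and likewise those of $L_\mu$, are as small as we please.

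Then $L_\mu\omega L_\nu^{-1}$ is a path from $W_\nu$ to $W_\mu$, equal to $U$ in $\St_n(\cA)$. By Lemma \ref{approx} and openness, $W_\nu$ and $W_\mu$ are joined by a finite sequence of admissible bases of $\Lambda$, each obtained from the one before by an elementary row operation over $R$.

We now turn admissible bases into presentations. Introduce one more vertex $*$, and the form
\[
H=(1-f)e_0-\sum_{i\in J}b_ie_i-e_* .
\]
Let $\tilde z$ be a form in $e_0$ and the $e_i$, $i\in J$, which represents $z$. For an admissible basis $W$, consider the presentations with the following rows.
\begin{itemize}
\item Row $0$ is $H$.
\item For $i\in J$, row $i$ is the $i$th relation of $W$ plus a multiple $y_iH$.
\item Row $*$ is congruent to $\tilde z-H$ modulo $\Lambda+RH$, and no edge of length zero leaves $*$.
\end{itemize}
Lemma \ref{open} supplies $y_i\in R$ for which the edge multiplicities in row $i$ are nonnegative. A suitable row $*$, which does not depend on $W$, is constructed below. There are no cycles of length zero, by condition (3) and because $b(0)=0$. The dimension group of each of these presentations is $Q/Rz$.

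By Lemma \ref{onerow}, different choices of these rows give conjugate SFTs, and so do two admissible bases which differ by one elementary operation. All these conjugacies induce the identity on $Q/Rz$. It therefore suffices to pass by moves from $P_\nu$ to a presentation of this kind for $W_\nu$; the same argument applies to $\mu$.

Expand the edges leaving $0$ in $P_\nu$ until they all have positive length and include the loops $f+f_0$ and the edges $b_i$, $i\in J_\nu$. Take the resulting row as $\tilde z$. Keep the edges $f$ and $b_i$ at $0$, and route all the others through $*$ by an edge of length zero. The rows at $0$ and $*$ become
\[
H_\nu=(1-f)e_0-\sum_{i\in J_\nu}b_ie_i-e_*,\qquad \rho_*=\tilde z-H_\nu .
\]

For $s\in J\setminus J_\nu$, let $\rho_s$ be the $s$th relation of $W_\nu$. It differs from $e_s-\gamma_se_0$ by a form in $e_0$ and the $e_i$, $i\in J_\nu$, which is as small as we please. Apply Lemma \ref{open} with the monomials $b_i$, $i\in J_\nu$. It allows us to adjoin $s$ as a vertex with no incoming edges and with row $\rho_s+y_sH_\nu$.

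Next consider the form
\[
Y=\rho_*-\sum_sb_s(\rho_s-e_s),
\]
which involves none of the $e_s$. Up to a small error it is $\rho_*+\sum_sb_s\gamma_se_0$. Since $*$ has the edge $f_0$ to $0$, condition \eqref{budget} and Lemma \ref{open} give $y\in tR$ such that $Y+yH_\nu$, as a row at $*$, has nonnegative edge multiplicities. Its edges have positive length. By Lemma \ref{onerow} we may replace $\rho_*$ with
\[
\rho_*-\sum_sb_s\rho_s+yH_\nu=Y+yH_\nu-\sum_sb_se_s .
\]

Finally, expand the edges $b_s:*\to s$ backward. This substitutes $e_*+\sum_sb_se_s$ for $e_*$. The rows at $0$, $s$ and $*$ become $H$, $\rho_s+y_sH$ and $Y+yH$, and the rows in $J_\nu$ do not change. Since $Y=\tilde z-H-\sum_sb_s\rho_s$, this presentation has the required form.
\end{proof}

We now construct paths. Call $V=I-N$ \emph{positive} if $N\ge0$, $N(0)$ is nilpotent, $N(r)$ has spectral radius less than $1$, and the entries of $V\gamma$ lie in $\cK$. Positive matrices are admissible, and each $V_\nu$ is positive. We use two operations.

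The first is \emph{elimination}. For $i\ne j$, add $N_{ij}/(1-N_{jj})$ times row $j$ to row $i$. This clears the entry $(i,j)$ and preserves positivity. The condition on the spectral radius persists because a positive vector $v$ with $V(r)v>0$ keeps that property. Clearing the columns one after another gives a path from any positive matrix to a positive diagonal one.

The second is \emph{transfer}. Suppose that a positive diagonal matrix has entry $1-g$ at $i$ and entry $1$ at $j$. Let $g=g'+pq$ with $g',p,q\ge0$, and suppose that
\begin{equation}\label{transfer}
\gamma_j-q\gamma_i\in\cK,\qquad (1-g')\gamma_i-p\gamma_j\in\cK .
\end{equation}
Applying $x_{ji}(-q/(1-g))$, then $x_{ij}(-p)$, and then eliminating the columns $i$ and $j$ in turn gives a path of positive matrices
\[
\begin{pmatrix}1-g&0\\0&1\end{pmatrix}\to
\begin{pmatrix}1-g&0\\-q&1\end{pmatrix}\to
\begin{pmatrix}1-g'&-p\\-q&1\end{pmatrix}\to
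\begin{pmatrix}1-g'&0\\0&\frac{1-g}{1-g'}\end{pmatrix}.
\]
When $g'=0$ this path is the word $T_{ij}(p,q)$, and it moves the entry $1-g$ from $i$ to $j$.

\begin{lem}\label{rearrange}
Let two positive diagonal matrices have the same entries different from $1$, counted with multiplicity. After auxiliary indices are adjoined, they are joined by a path.
\end{lem}

\begin{proof}
We first move one entry $1-g$ from an index $i$ to an index $j$ with entry $1$, assuming only that $(1-g)\gamma_j\in\cK$. Write $\xi\prec\eta$ if $\eta-\xi$ and $\xi-g\eta$ lie in $\cK$. This is an open condition, and it is \eqref{transfer} for $(p,q)=(g,1)$.

Put $\xi_l=\gamma_i+g^l\gamma_j\in\cK$. Then $\xi_{l+1}\prec\xi_l$, because
\[
\xi_l-\xi_{l+1}=g^l(1-g)\gamma_j,\qquad \xi_{l+1}-g\xi_l=(1-g)\gamma_i .
\]
Since $\|g\|<1$ and $\cK$ is open, we also have $\gamma_i\prec\xi_l$ for large $l$. So a finite chain leads from $\gamma_i$ to $\xi_0=\gamma_i+\gamma_j$. By symmetry, another leads from $\gamma_j$ to $\xi_0$. Approximate the terms other than $\gamma_i,\gamma_j$ by polynomials, and adjoin an auxiliary index for each. Now transfer along the first chain and back along the second.

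In general, first move every entry different from $1$ to a new auxiliary index, whose value of $\gamma$ is close to the old one. Then move the entries one at a time to their destinations.
\end{proof}

\begin{lem}\label{connect}
After auxiliary indices are adjoined, there is a path from $V_1$ to each $V_\nu$.
\end{lem}

\begin{proof}
By elimination, join $V_\nu$ to a positive diagonal matrix, with entries $1-g_i$ for $i\in J_\nu$ and $1$ elsewhere. Let $g$ be one of the nonzero $g_i$, and let $k$ be its least exponent. We may split $1-g$ into the two entries
\[
1-t^k\quad\text{and}\quad (1-g)/(1-t^k).
\]
To do so, use a transfer with $g'=t^k$, $p=g-t^k$ and $q=1$. The conditions \eqref{transfer} hold for $\gamma_j=\gamma_i+t^l$ when $l$ is large, and hence for a nearby polynomial. By Lemma \ref{rearrange} we can then return the second factor to the index $i$, and keep $1-t^k$ at an auxiliary index.

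Repeat this until the entries on $J_\nu$ are congruent to $1$ modulo $t^M$. The process removes, in order, the factors of an expansion $1-g_i=\prod_k(1-t^k)^{a_k}$ with integers $a_k\ge0$. This product converges at $r$, by monotone convergence applied to its reciprocal. So the entries left on $J_\nu$ tend to $1$ in $\cA$ as $M\to\infty$.

The total number of entries $1-t^k$ removed, for $k<M$, is the exponent of $1-t^k$ in $\det(I-N_\nu)$. It does not depend on $\nu$. By Lemma \ref{rearrange}, we may place these entries at the same auxiliary indices for all $\nu$. Call the resulting diagonal matrix $D_\nu$.

The matrices $D_\nu$ have equal determinants and agree outside the fixed set $J_1\cup\dots\cup J_m$. On that set they tend to the identity matrix, which is admissible. For large $M$, Lemma \ref{small}(1), applied on that set, gives a path from $D_1$ to $D_\nu$. The accuracy required does not depend on the auxiliary indices, since the relevant entries in their columns remain zero.
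\end{proof}

The next lemma is the only place where periodic points are required to exist.

\begin{lem}\label{rotate}
Suppose that $k\ge2$ is not a missing period. After auxiliary indices are adjoined, $\sigma_k$ is the class of a path from $V_1$ to itself.
\end{lem}

\begin{proof}
The exponent of $1-t^k$ in $\det(I-N_1)$ is the number of orbits of least period $k$ in the SFT of $N_1$. It is positive by Prop. \ref{pointed}(1). So the previous proof gives a path from $V_1$ to a positive diagonal matrix with an entry $1-t^k$.

Adjoin an index $i$ with $(1-t)\gamma_i\in\cK$; a long truncation of $1/(1-t)$ will serve as $\gamma_i$. Then $(1-t^l)\gamma_i\in\cK$ for all $l\ge1$, so we can move the entry to $i$. Adjoin $j$ with $\gamma_j=\gamma_i+t^h$, where $h$ is large. The conditions \eqref{transfer}, with $g'=0$, hold both for $(p,q)=(t^k,1)$ and for $(p,q)=(t^{k-1},t)$.

Move the entry to $j$ by the first transfer, bring it back by the inverse of the second, and retrace the path to $V_1$. By \eqref{sigma}, this gives a conjugate of the central element $\sigma_k$.
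\end{proof}

We are now ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Choose words $U_\nu$ over $R$ with $U_\nu W_1=W_\nu$. By Lemma \ref{connect}, choose paths $\omega_\nu$ from $V_1$ to $V_\nu$. Then
\[
\tau_\nu=\omega_\nu^{-1}L_\nu^{-1}U_\nu L_1
\]
is a loop on $n=\#J$ indices, and we may assume $n\ge5$.

Let $\mathcal G\subset K_2(\cA)$ consist of the classes of paths from $V_1$ to itself, where further auxiliary indices are allowed. This is a subgroup. By Lemma \ref{rotate}, it contains $\sigma_k$ whenever $k$ is not a missing period. By openness, it contains the group $\cS$ of Prop. \ref{K2} for small $\epsilon$.

By Prop. \ref{K2} and \eqref{sigma}, each $\tau_\nu$ is congruent, modulo $\mathcal G$ and $\{-1,-1\}$, to an element
\[
\prod_{k\ \mathrm{missing}}\sigma_k^{a_k},\qquad 0\le a_k<k .
\]
There are $d(X_1)<m$ such expressions. Hence, for some $\mu\ne\nu$ and some power $\zeta$ of $\{-1,-1\}$, the element $\zeta\tau_\mu\tau_\nu^{-1}$ is the class of a path $\omega$ from $V_1$ to itself.

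Put $U=\zeta U_\mu U_\nu^{-1}$. This is a word over $R$ with $UW_\nu=W_\mu$. Since $K_2(\cA)$ is central, in $\St(\cA)$ we have
\[
L_\mu^{-1}UL_\nu=\omega_\mu\,\omega\,\omega_\nu^{-1},
\]
and the right hand side is a path from $V_\nu$ to $V_\mu$. Prop. \ref{realize} now gives a conjugacy $X_\nu\to X_\mu$ inducing the identity on $Q/Rz$. By Prop. \ref{pointed}(3), its composition with a suitable power of the shift induces $\theta_\mu^{-1}\theta_\nu$.
\end{proof}

\end{document}
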